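\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbS}{\mathbb{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\forces}{\Vdash}
\newcommand{\KP}{\mathsf{KP}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\PCA}[1]{\Pi^1_{#1}\text{-}\mathsf{CA}_0}
\newcommand{\Det}{\mathrm{Det}(\Sigma_1^1)}
\newcommand{\ON}{\mathrm{ON}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\finseq}{{}^{<\omega}\omega}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title{Analytic Determinacy and $0^\sharp$ in Second Order Arithmetic}
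\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be a Borel function which sends each well-founded tree $y$ on $\omega$ to a binary relation on $\omega$ in which every element of $L_{|y|}$ is represented. It is shown in $\Pi^1_3$-$\mathsf{CA}_0$ that if there is such a function, then $0^\sharp$ exists. Hence second order arithmetic proves Harrington's theorem that lightface $\Sigma_1^1$ determinacy implies the existence of $0^\sharp$. This confirms a conjecture of Woodin.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

This paper concerns lightface analytic determinacy, denoted $\Det$. It asserts the determinacy of every game of length $\omega$ on the natural numbers whose payoff set is $\Sigma_1^1$ without real parameters. Martin \cite{Martin-Analytic} derived $\Det$ from the existence of $0^\sharp$. Harrington \cite{Harrington} proved the converse. His proof needs only $\Sigma_1^1$ Turing determinacy, which states that every $\Sigma_1^1$ set closed under Turing equivalence contains or is disjoint from a cone. The Martin--Harrington theorem is the prototype for the equivalences between determinacy and large cardinal principles.

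Both $\Det$ and ``$0^\sharp$ exists'' are sentences of second order arithmetic. The known proofs of Harrington's theorem, including the forcing-free proof of Sami \cite{Sami}, nevertheless use much larger objects. They first establish Harrington's principle $\HP$: there is a real $z$ so that every $z$-admissible ordinal is a cardinal of $L$. An argument of Silver then produces $0^\sharp$ from $\HP$ by collapsing a countably closed elementary substructure of a level of $L[z]$ above $\omega_2^{L[z]}$.

Let $\Z_n$ denote $n^{\text{th}}$ order arithmetic. The first of these two steps can be carried out in $\Z_2$ and the second in $\Z_4$. Cheng and Schindler \cite{Cheng-Schindler} showed that $\Z_2 + \HP$ is equiconsistent with $\mathsf{ZFC}$, and that $\Z_3 + \HP$ is equiconsistent with $\mathsf{ZFC}$ together with a remarkable cardinal. (See also \cite{Cheng-Set-Model}.) So the second step is unprovable even in $\Z_3$, and $\Z_4$ has remained the weakest of these systems known to prove Harrington's theorem.

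The boldface theorem, in which determinacy is assumed relative to every real, is provable in $\Z_2$; see \cite{Cheng-Book}. The lightface hypothesis differs in that it cannot be applied again relative to a strategy which it has produced. The following is the problem motivating \cite{Cheng-Schindler} and the monograph \cite{Cheng-Book}. Woodin has conjectured that the answer is positive.

\begin{question}\label{main question}
Does $\Z_2$ prove that $\Det$ implies the existence of $0^\sharp$?
\end{question}

It will be shown that it does, and that comprehension for $\Pi^1_3$ formulas is enough. Call a Borel function $\Phi$ a \emph{Borel presentation of $L$} if, for every well-founded tree $y$, $\Phi(y)$ is a binary relation on $\omega$ containing a copy of each element of $L_{|y|}$. Here $|y|$ is the rank of $y$. (See Definition \ref{presentation}.)

\medskip
\noindent\textbf{Theorem \ref{main theorem}.} $\PCA{3}$ proves that the following are equivalent: (1) $\Det$; (2) $\Sigma_1^1$ Turing determinacy; (3) there is a Borel presentation of $L$; (4) $0^\sharp$ exists.
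\medskip

(A preprint of Aguilera and Lubarsky entitled \emph{Harrington's principle in second-order arithmetic} is cited in \cite{Aguilera-Kouptchinsky-Yokoyama}. It was not available for comparison.)

In particular, $\Z_2$ proves that $\Sigma_1^1$ Turing determinacy implies full $\Sigma_1^1$ determinacy. In view of \cite{Cheng-Schindler}, both are strictly stronger than $\HP$ over $\Z_2$ and over $\Z_3$.

The method is taken from the work of Chan, Harrison-Trainor, and Marks \cite{Chan-Harrison-Trainor-Marks} on Borel functions $\Phi$ which classify the relation $\omega_1^x = \omega_1^y$ by countable structures. They evaluate $\Phi$ at a generic tree for Steel's forcing. The forcing relation then defines the infinitary theory of the resulting structure inside an admissible set $L_\sigma[z]$ which need not contain the structure. They compute the L\'evy complexity of a property of this theory, namely that a formula isolates a type, and choose $L_\sigma[z]$ sufficiently elementary for the property to pass to an end extension.

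The same plan is applied here to a Borel presentation of $L$, with well-founded end extensions in place of their ill-founded ones. The property to be transferred is that the ordinal $\sigma$ \emph{itself} belongs to a given element of the generic structure. The sentence which expresses this does not belong to $L_\sigma[z]$. The new observation is that whether it is forced is still a $\Sigma_3$ property of $L_\sigma[z]$, uniformly in $\sigma$ (Lemma \ref{local definability}). It follows that the heights of the $\Sigma_2$-elementary levels of $L[z]$ are indiscernibles for $L$. Neither $\HP$ nor any uncountable set is used.

The remaining ingredients are classical. The retagging lemma is due to Steel \cite{Steel}. Fact \ref{determinacy gives presentation} and the retagging argument for Lemma \ref{names exist} are adapted from Harrington's derivation of $\HP$ in \cite{Harrington}. The passage from single ordinals to tuples at the end of the proof follows Rowbottom's argument for normal measures.

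\section{Basics}\label{Basics}

All results are proved in $\PCA{3}$. As in \cite{Simpson} Section VII.3, this theory is identified with its conservative extension in the language of set theory. There every set is countable, every well-founded relation has a collapsing function, and $\Sigma_2$-separation holds. A reader interested only in Question \ref{main question} may work instead in $\mathsf{ZFC}^-$ together with ``every set is countable'', which is the formulation of $\Z_2$ in \cite{Cheng-Schindler}.

$\KP$ is Kripke--Platek set theory, including infinity. The standard facts about admissible sets \cite{Barwise} and hyperarithmetic theory \cite{Sacks} are used freely. These include $\Sigma_1$-recursion, $\Sigma_1^1$-boundedness, and the truncation lemma, by which the well-founded part of an $\omega$-model of $\KP$ is admissible. They also include the Gandy basis theorem, by which every nonempty $\Sigma_1^1(w)$ set has an element $x$ with $\omega_1^{w \oplus x} = \omega_1^w$. The notation $M \prec_n N$ means that $M$ is a $\Sigma_n$-elementary substructure of $N$.

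\begin{fact}\label{inner model}
Let $z$ be a real. Let $H(z)$ be the class of sets which are hereditarily countable in $L[z]$.
\begin{enumerate}[(I)]
\item $H(z)$ is transitive and satisfies $\PCA{3}$ and $V = L[z]$.
\item $\Pi^1_2$ statements about reals of $H(z)$ are absolute between $H(z)$ and $V$.
\item $H(z)$ satisfies that there are unboundedly many $\sigma$ with $L_\sigma[z] \prec_2 V$.
\end{enumerate}
\end{fact}

\begin{proof}
See \cite{Simpson} Sections VII.4 and VII.5 for (I) and (II). By Sections VII.6 and VII.7 there, $\PCA{3} + V = L[z]$ proves strong $\Sigma^1_3$ dependent choice, and hence that every real belongs to a countable coded $\beta_3$-model. Since $\Sigma_2$ statements about sets translate to $\Sigma^1_3$ statements about their codes, the sets coded in such a model form a transitive $M \prec_2 V$. If $z \in M$, then $M$ satisfies the $\Pi_2$ statement $V = L[z]$ and so is some $L_\sigma[z]$. This gives (III).
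\end{proof}

Note that (III) implies $\Sigma_1$-collection in $H(z)$, and that each $L_\sigma[z]$ as in (III) is admissible.

\begin{definition}\label{zero sharp}
(See \cite{Kanamori} Section 9.) A blueprint is the theory $T$ of a structure $(L_\delta, \in, i_k)_{k \in \omega}$, where $\delta > \omega$ is a limit ordinal and $i_0 < i_1 < \cdots$ are indiscernible ordinals of $L_\delta$. Let $c_k$ be the constant symbol for $i_k$. For infinite $\alpha$, let $\mathcal{M}(T,\alpha)$ be the model generated under the definable Skolem functions by a sequence of indiscernibles of ordertype $\alpha$ whose increasing tuples satisfy $T$.

``$0^\sharp$ exists'' means that there is a blueprint $T$ with the following properties, where $t$ ranges over Skolem terms.
\begin{enumerate}[(a)]
\item $\mathcal{M}(T,\alpha)$ is well-founded for all countably infinite $\alpha$.
\item $T$ contains ``if $t(c_0, \dots, c_{n-1})$ is an ordinal, then it is less than $c_n$''.
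\item $T$ contains ``if $t(c_0, \dots, c_{m+n}) < c_m$, then $t(c_0, \dots, c_{m+n}) = t(c_0, \dots, c_{m-1}, c_{m+n+1}, \dots, c_{m+2n+1})$''.
\end{enumerate}
\end{definition}

Condition (a) is $\Pi^1_2$. So by Fact \ref{inner model}, if $0^\sharp$ exists in some $H(z)$, then $0^\sharp$ exists.

\begin{fact}\label{martin}
(Martin \cite{Martin-Analytic}) If $0^\sharp$ exists, then $\Det$ holds.
\end{fact}

\begin{proof}
The argument is recalled to show that it needs only countable ordinals. After adding a dummy move to exchange the players, one may assume that the payoff set $A$ of Player I is $\Pi^1_1$. Assign recursively to each position $s$ of length $2k$ a linear ordering $<_s$ of $k$, so that longer positions extend the ordering and $x \in A$ if and only if ${<_x} = \bigcup_k {<_{x \upharpoonright 2k}}$ is a well-ordering. In the game $G_\gamma$, after $x \upharpoonright (2k+2)$ has been played, Player I must also play $\xi_k < \gamma$ so that $j \mapsto \xi_j$ preserves $<_{x \upharpoonright (2k+2)}$. Player I wins the infinite runs. If Player I has a winning strategy in some $G_\gamma$, then Player I has one for $A$. Suppose there is no such $\gamma$.

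Let $T$ be as in Definition \ref{zero sharp}. By (a), (b), and (c), $\mathcal{M}(T,\omega)$ and $\mathcal{M}(T,\omega \cdot 2)$ collapse to distinct levels of $L$, the first elementary in the second. So $T$ includes $\mathsf{ZF}^-$. For infinite $\alpha$, identify $\mathcal{M}(T, \alpha + \omega)$ with its collapse $L_\delta$, and let $\langle i_\xi : \xi < \alpha + \omega\rangle$ be its indiscernibles. The closed game $G_{i_\alpha}$ is determined in $L_\delta$, and a strategy which wins it in $L_\delta$ wins it in $V$. So $L_\delta$ has a $<_L$-least winning strategy $\tau_\alpha$ for Player II.

If the ordinals in a legal position are indiscernibles, then their order is determined by the integer moves. The response of $\tau_\alpha$ can then be computed from $T$ and the integer moves, independently of $\alpha$. This defines a strategy $\tau$ for Player II in the original game. Suppose some $x \in A$ is played according to $\tau$. Let $\alpha$ be the ordertype of $<_x$. An embedding of $<_x$ into $\{i_\xi : \xi < \alpha\}$ gives an infinite run of $G_{i_\alpha}$ according to $\tau_\alpha$, which is impossible.
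\end{proof}

\begin{definition}\label{sentences}
The \emph{sentences} are generated from atoms $s \in \finseq$ by negation and by conjunctions $\bigwedge \Gamma$ of sets of sentences. For $y \subseteq \finseq$, let $y \models s$ if and only if $s \in y$, and extend $\models$ in the usual way. Let $\bigvee \Gamma$ abbreviate $\neg \bigwedge \{\neg \varphi : \varphi \in \Gamma\}$. The \emph{level} of a sentence is the limit ordinal given by
$$o(s) = \omega, \qquad o(\neg \varphi) = o(\varphi) + \omega, \qquad o\Big(\bigwedge \Gamma\Big) = \sup(\{\omega\} \cup \{o(\varphi) : \varphi \in \Gamma\}).$$

A Borel function $\Phi$ from subsets of $\finseq$ to binary relations on $\omega$ is given by a family of sentences $\bar\varepsilon = \langle \varepsilon_{m,n} : m,n \in \omega\rangle$, called its \emph{code}, where $(m,n) \in \Phi(y)$ if and only if $y \models \varepsilon_{m,n}$.
\end{definition}

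\begin{definition}\label{presentation}
Let $E \subseteq \omega \times \omega$. A number $n$ \emph{represents} a set $x$ in $E$ if $E$ is well-founded below $n$ and $\pi(n) = x$, where $\pi(k) = \{\pi(m) : m \mathrel{E} k\}$ is the collapsing function. $E$ is not required to be extensional.

A Borel function $\Phi$ is a \emph{Borel presentation of $L$} if for every nonempty well-founded tree $y \subseteq \finseq$, each element of $L_{|y|}$ is represented in $\Phi(y)$.
\end{definition}

\begin{fact}\label{determinacy gives presentation}
(Essentially \cite{Harrington}) $\Sigma_1^1$ Turing determinacy implies that there is a Borel presentation of $L$.
\end{fact}

\begin{proof}
Let $B$ be the set of reals $x$ which compute an $\omega$-model $(\omega,E)$ of $\KP$ so that each $x$-recursive linear ordering is either ill-founded or isomorphic to an initial segment of the ordinals of $(\omega,E)$. $B$ is $\Sigma_1^1$ and closed under Turing equivalence. If $E$ witnesses $x \in B$, then its well-founded part is an admissible set of height at least $\omega_1^x$. So every element of $L_{\omega_1^x}$ is represented in $E$.

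Let $w$ be any real. By the Gandy basis theorem, there is an $\omega$-model $(\omega,E)$ of $\KP$ containing $w$ with $\omega_1^{w \oplus E} = \omega_1^w$. Its well-founded part is admissible and contains $w$, so it has height at least $\omega_1^w$. Thus $w \oplus E \in B$. This shows that $B$ meets every cone. Hence $B$ contains a cone, say with base $w_0$.

Let $\Phi(y)$ be the disjoint union, over all indices $e$, of the $e^{\text{th}}$ binary relation recursively enumerable in $y \oplus w_0$. A pairing function makes this a relation on $\omega$, and $\Phi$ is Borel. If $y$ is a well-founded tree, then $|y| < \omega_1^{y \oplus w_0}$ and one of the summands witnesses $y \oplus w_0 \in B$. So every element of $L_{|y|}$ is represented in $\Phi(y)$.
\end{proof}

The following is a variant of Steel's forcing in which the tag $0$ marks the nodes left out of the generic tree.

\begin{definition}\label{steel forcing}
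Fix a hereditarily finite set $\infty$ which is not an ordinal. By convention, $\alpha < \infty$ for all ordinals $\alpha$, and $\infty < \infty$. A \emph{condition} is a function $p$ from a finite tree on $\omega$ into $\ON \cup \{\infty\}$ so that whenever $s \cat i \in \dom(p)$, either $p(s \cat i) < p(s)$ or $p(s \cat i) = p(s) = 0$. The values of $p$ are called tags. Let $q \leq p$ if and only if $q \supseteq p$. For a limit ordinal $\lambda$, let $\bbS_\lambda$ be the set of conditions with tags in $\lambda \cup \{\infty\}$. For $p \in \bbS_\lambda$, define:
\begin{enumerate}[$\bullet$]
\item $p \forces_\lambda s$ if and only if $s \in \dom(p)$ and $p(s) \neq 0$.
\item $p \forces_\lambda \bigwedge \Gamma$ if and only if $p \forces_\lambda \varphi$ for all $\varphi \in \Gamma$.
\item $p \forces_\lambda \neg\varphi$ if and only if there is no $q \leq p$ in $\bbS_\lambda$ with $q \forces_\lambda \varphi$.
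\end{enumerate}
For a limit ordinal $\beta$, let $p^\beta \in \bbS_\beta$ be the condition obtained from $p$ by changing each ordinal tag $\geq \beta$ to $\infty$.
\end{definition}

Unwinding the abbreviation for disjunction gives
\begin{equation}\label{disjunction}
p \forces_\lambda \bigvee \Gamma \iff (\forall r \leq p)(\exists r' \leq r)(\exists \varphi \in \Gamma)(r' \forces_\lambda \varphi),
\end{equation}
where $r$ and $r'$ range over $\bbS_\lambda$.

For a filter $G \subseteq \bbS_\lambda$, let $h_G = \bigcup G$ and $y_G = \{s \in \dom(h_G) : h_G(s) \neq 0\}$. The usual inductions on sentences show the following. Forcing is preserved under extending the condition. If $p$ does not force $\varphi$, then some extension of $p$ forces $\neg\varphi$. If $G$ meets a suitable countable family of dense sets, then $y_G \models \varphi$ if and only if some element of $G$ forces $\varphi$. Since $\bbS_\lambda$ is countable, such filters exist in $V$ through any condition. In particular, if $p \forces_\lambda \varphi$ and every $y$ satisfying $\varphi$ satisfies $\psi$, then $p \forces_\lambda \psi$.

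\begin{lemma}\label{retagging}
(Retagging lemma; Steel \cite{Steel}) Let $\varphi$ be a sentence. Let $\beta$, $\lambda$, and $\lambda'$ be limit ordinals with $o(\varphi) \leq \beta \leq \lambda, \lambda'$. If $p \in \bbS_\lambda$, $q \in \bbS_{\lambda'}$, and $p^\beta = q^\beta$, then $p \forces_\lambda \varphi$ if and only if $q \forces_{\lambda'} \varphi$.
\end{lemma}

\begin{proof}
Use induction on $\varphi$. Atoms and conjunctions are immediate. Let $\varphi = \neg\psi$ and $\gamma = o(\psi)$, so that $\gamma + \omega \leq \beta$. By symmetry and the induction hypothesis, it suffices to find, for each $p_1 \leq p$ in $\bbS_\lambda$, some $q_1 \leq q$ in $\bbS_{\lambda'}$ with $p_1^\gamma = q_1^\gamma$.

Let $U$ be the finite tree of those $s \in \dom(p_1)$ with $p_1^\gamma(s) = \infty$. For $s \in U$, let $k(s)$ be the rank of $s$ in $U$. Define $q_1$ on $\dom(p_1)$ by
$$q_1(s) = \begin{cases} q(s) & s \in \dom(p), \\ p_1(s) & s \notin \dom(p) \text{ and } s \notin U, \\ \gamma + k(s) & s \notin \dom(p) \text{ and } s \in U. \end{cases}$$
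Then $q_1$ agrees with $p_1$ outside $U$ and has no tag below $\gamma$ on $U$. Its new tags are below $\gamma + \omega \leq \lambda'$. It remains to check that $q_1(t) < q_1(s)$ when $t = s \cat i$ belongs to $U \setminus \dom(p)$.

If $s \notin \dom(p)$, this holds because $k(t) < k(s)$. Suppose $s \in \dom(p)$. If $q(s)$ is $\infty$ or an ordinal $\geq \gamma + \omega$, the inequality is clear. Otherwise $q(s) = p(s)$ is an ordinal. Then $p_1$ takes strictly decreasing ordinal values $\geq \gamma$ along each chain in $U$ which begins at $t$. So $\gamma + k(t) \leq p_1(t) < p(s) = q(s)$.
\end{proof}

\begin{definition}\label{global forcing}
Write $p \forces \varphi$ if $p \forces_\lambda \varphi$ for some limit ordinal $\lambda \geq o(\varphi)$ with $p \in \bbS_\lambda$.
\end{definition}

By Lemma \ref{retagging}, ``some'' may be replaced by ``every''. The function $o$ and the function $(\lambda,\varphi) \mapsto \{p \in \bbS_\lambda : p \forces_\lambda \varphi\}$ are defined by $\Sigma_1$-recursion. Hence $\forces$ is $\Delta_1$, and the same definitions compute it correctly in every admissible set. The lemma also gives
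\begin{equation}\label{truncate}
p \forces \varphi \iff p^\beta \forces \varphi \qquad \text{for all limit ordinals } \beta \geq o(\varphi).
\end{equation}

\section{Analytic Determinacy and \texorpdfstring{$0^\sharp$}{Zero Sharp}}\label{Main Section}

Suppose $\Phi$ is a Borel presentation of $L$. Every constructible set is represented in $\Phi(y_G)$ for a generic tree of large enough rank. Truncating the tags of a condition which forces this gives a finite description of an initial part of the set. The first goal is to show that inside a $\Sigma_2$-elementary level of $L[z]$, such descriptions determine entire classes. The second is to show that these classes do not distinguish the heights of later $\Sigma_2$-elementary levels.

\begin{definition}\label{setting}
Let $\Phi$ be a Borel presentation of $L$ with code $\bar\varepsilon$. Let $z$ be a real and assume $V = H(z)$. Let $\CA_\sigma = L_\sigma[z]$ and
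$$C = \{\sigma \in \ON : z, \bar\varepsilon \in \CA_\sigma \text{ and } \CA_\sigma \prec_2 V\}.$$

By recursion on the set $x$, define for all $n \in \omega$ the sentences
\begin{align*}
\delta_{x,n} &= \bigwedge_{u \in x} \mu_{u,n} \ \wedge \ \bigwedge_{k \in \omega} \bigvee \big(\{\neg\varepsilon_{k,n}\} \cup \{\delta_{u,k} : u \in x\}\big), \\
\mu_{x,n} &= \bigvee_{m \in \omega} (\varepsilon_{m,n} \wedge \delta_{x,m}).
\end{align*}
\end{definition}

By Fact \ref{inner model}, $C$ is unbounded. If $\sigma \in C$, then $\CA_\sigma$ is admissible and its constructible universe is $L_\sigma$. Since being constructible is $\Sigma_1$, one also has $\CA_\sigma \cap L = L_\sigma$.

An induction on $x$ shows that $y \models \delta_{x,n}$ if and only if $n$ represents $x$ in $\Phi(y)$. So $y \models \mu_{x,n}$ if and only if some $\Phi(y)$-predecessor of $n$ represents $x$. The maps $(x,n) \mapsto \delta_{x,n}$ and $(x,n) \mapsto \mu_{x,n}$ are defined by $\Sigma_1$-recursion from $\bar\varepsilon$. Thus if $\sigma \in C$ and $x \in \CA_\sigma$, these sentences and their negations belong to $\CA_\sigma$ and have level below $\sigma$.

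\begin{definition}\label{names}
Assume the setting of Definition \ref{setting}. A \emph{name} is a pair $\nu = (p,n)$, where $p$ is a condition and $n \in \omega$, so that for every $u \in L$, either $p \forces \mu_{u,n}$ or $p \forces \neg\mu_{u,n}$. Let
$$X_\nu = \{u \in L : p \forces \mu_{u,n}\}.$$
\end{definition}

Being a name is $\Pi_1$ in the parameter $\bar\varepsilon$. Both $X_\nu$ and $L \setminus X_\nu$ are $\Sigma_1$ in $\nu$ and $\bar\varepsilon$.

\begin{lemma}\label{names exist}
Assume the setting of Definition \ref{setting}. Let $\kappa \in C$, and let $x \subseteq L_\kappa$ be constructible. There is a name $\nu \in \CA_\kappa$ with $X_\nu \cap L_\kappa = x$.
\end{lemma}

\begin{proof}
Choose $\beta > \kappa$ with $x \in L_\beta$. Choose a limit ordinal $\lambda > \beta$ with $\lambda \geq o(\delta_{x,n})$ for all $n$. Let $G \subseteq \bbS_\lambda$ be a sufficiently generic filter with $h_G(\emptyset) = \beta$. Then $h_G$ takes ordinal values and is strictly decreasing along the branches of $y_G$. By genericity, a node with tag $\gamma$ has immediate successors with every tag below $\gamma$. So if $s$ has rank $\rho$ in $y_G$, then $h_G(s) = 1 + \rho$. Hence $y_G$ is a well-founded tree of rank $\beta$.

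Since $\Phi$ is a presentation of $L$, there is an $n$ with $y_G \models \delta_{x,n}$. Let $q \in G$ force $\delta_{x,n}$. Any $y$ which satisfies $\delta_{x,n}$ satisfies $\mu_{u,n}$ exactly when $u \in x$. So $q \forces \mu_{u,n}$ for $u \in x$, and $q \forces \neg\mu_{u,n}$ for $u \in L_\kappa \setminus x$. All of these sentences have level below $\kappa$. By (\ref{truncate}), they are also forced by $p = q^\kappa$, which belongs to $\CA_\kappa$.

Let $\nu = (p,n)$. It has been shown that $\CA_\kappa \models$ ``$\nu$ is a name''. This statement is $\Pi_1$, so $\nu$ is a name. By construction, $X_\nu \cap L_\kappa = x$.
\end{proof}

The next lemma is the main point of the paper. It states that $\CA_\sigma$ can determine whether its own ordinal height belongs to $X_\nu$.

\begin{lemma}\label{local definability}
Assume the setting of Definition \ref{setting}. There is a $\Sigma_3$ formula $\theta$ so that for all $\sigma \in C$ and all names $\nu \in \CA_\sigma$,
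$$\sigma \in X_\nu \iff \CA_\sigma \models \theta(\nu,\bar\varepsilon).$$
\end{lemma}

\begin{proof}
Let $\nu = (p,n)$. For $\xi < \sigma$, the sentences $\varepsilon_{k,m}$, $\delta_{\xi,k}$, $\mu_{\xi,m}$, and their negations have level below $\sigma$. Therefore $o(\delta_{\sigma,m}) \leq \sigma + \omega$ and $o(\neg\mu_{\sigma,n}) \leq \sigma + \omega \cdot 4 < \sigma \cdot 2$. So for all the sentences in this proof, $\forces$ can be computed in $\bbS_{\sigma \cdot 2}$. Let $q$, $r$, and $r'$ range over $\bbS_{\sigma \cdot 2}$.

The first claim is that
\begin{equation}\label{witness}
\sigma \in X_\nu \iff (\exists q \leq p)(\exists m \in \omega)(q \forces \varepsilon_{m,n} \wedge \delta_{\sigma,m}).
\end{equation}
The forward direction follows from (\ref{disjunction}). Conversely, such a $q$ forces $\mu_{\sigma,n}$, so $p$ does not force $\neg\mu_{\sigma,n}$. Since $\nu$ is a name and $\sigma \in L$, $p \forces \mu_{\sigma,n}$.

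Now expand $\delta_{\sigma,m}$. Apply (\ref{disjunction}) to the disjunctions displayed in Definition \ref{setting}, and apply (\ref{truncate}) to the sentences of level below $\sigma$. This shows that $q \forces \varepsilon_{m,n} \wedge \delta_{\sigma,m}$ if and only if the following three statements hold:
\begin{enumerate}[(i)]
\item $q^\sigma \forces \varepsilon_{m,n}$.
\item $(\forall \xi < \sigma)(q^\sigma \forces \mu_{\xi,m})$.
\item $(\forall k \in \omega)(\forall r \leq q)(\exists r' \leq r)(\exists \xi < \sigma)\big((r')^\sigma \forces \neg\varepsilon_{k,m} \text{ or } (r')^\sigma \forces \delta_{\xi,k}\big)$.
\end{enumerate}

Although $\bbS_{\sigma \cdot 2}$ is not a subset of $\CA_\sigma$, it has a definable copy there. For $\xi < \sigma$, code the tag $\xi$ by $(0,\xi)$ and the tag $\sigma + \xi$ by $(1,\xi)$. Leave $\infty$ unchanged. The ordinal tags are then coded by the elements of $2 \times \ON^{\CA_\sigma}$ under the lexicographic ordering. Conditions are finite, so their codes belong to $\CA_\sigma$. The class of codes, the extension relation on codes, and the relation ``the condition with this code extends $p$'' are $\Delta_1$ over $\CA_\sigma$. So is the map from the code of $r$ to $r^\sigma$, which replaces $(0,\xi)$ by $\xi$ and $(1,\xi)$ by $\infty$. None of these definitions mentions $\sigma$.

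In (i), (ii), and (iii), the relation $\forces$ is applied only to conditions and sentences which belong to $\CA_\sigma$. These instances are $\Delta_1$ over $\CA_\sigma$ in the parameter $\bar\varepsilon$, uniformly in $\sigma$. The quantifiers over $\xi < \sigma$ become quantifiers over the ordinals of $\CA_\sigma$. Hence the conjunction of (i), (ii), and (iii) is expressed over $\CA_\sigma$ by a fixed $\Pi_2$ formula about $m$, $n$, $\bar\varepsilon$, and the code of $q$. Substituting this formula into (\ref{witness}) gives $\theta$.
\end{proof}

\begin{definition}\label{kappa class}
Assume the setting of Definition \ref{setting}, and let $\kappa \in C$. A class $X \subseteq L$ is a \emph{$\kappa$-class} if $X \cap L_\kappa \in L$ and both $X$ and $L \setminus X$ are $\Sigma_1$ definable with parameters from $\CA_\kappa$.
\end{definition}

\begin{lemma}\label{properties of classes}
Assume the setting of Definition \ref{setting}, and let $\kappa \in C$.
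\begin{enumerate}[(I)]
\item For each constructible $x \subseteq L_\kappa$, there is a unique $\kappa$-class $X$ with $X \cap L_\kappa = x$. Every $\kappa$-class is $X_\nu$ for some name $\nu \in \CA_\kappa$.
\item If $X$ is a $\kappa$-class, then $X \cap L_\alpha \in L$ for every ordinal $\alpha$.
\item If $X$ is a $\kappa$-class and $\kappa \in X$, then $C \setminus \kappa \subseteq X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(I) Lemma \ref{names exist} gives a $\kappa$-class of the form $X_\nu$ with $X_\nu \cap L_\kappa = x$. The assertion that two given $\kappa$-classes differ is $\Sigma_1$ with parameters in $\CA_\kappa$. If it holds, then they differ at some element of $\CA_\kappa \cap L = L_\kappa$. This proves uniqueness, and the second statement follows.

(II) Let $X = X_\nu$ with $\nu \in \CA_\kappa$. For $\alpha < \kappa$, the set $X \cap L_\alpha$ belongs to $\CA_\kappa$ by $\Delta_1$-separation. It is constructible because $X \cap L_\kappa$ is. So it belongs to $L_\kappa$. Thus $\CA_\kappa$ satisfies
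$$(\forall \alpha \in \ON)(\exists w)(w \in L \wedge w = X_\nu \cap L_\alpha).$$
This statement is $\Pi_2$, so it holds in $V$.

(III) Again let $X = X_\nu$ with $\nu \in \CA_\kappa$. By Lemma \ref{local definability}, $\CA_\kappa \models \theta(\nu,\bar\varepsilon)$. Let $\sigma \in C \setminus \kappa$. Then $\CA_\kappa \prec_2 \CA_\sigma$, so $\Sigma_3$ statements pass upward from $\CA_\kappa$ to $\CA_\sigma$. Hence $\CA_\sigma \models \theta(\nu,\bar\varepsilon)$. By Lemma \ref{local definability} once more, $\sigma \in X$.
\end{proof}

\begin{theorem}\label{main theorem}
$\PCA{3}$ proves that the following are equivalent.
\begin{enumerate}[(1)]
\item $\Det$.
\item $\Sigma_1^1$ Turing determinacy.
\item There is a Borel presentation of $L$.
\item $0^\sharp$ exists.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) implies (2) by Martin's cone argument \cite{Martin-Cone}. (2) implies (3) by Fact \ref{determinacy gives presentation}. (4) implies (1) by Fact \ref{martin}. It remains to show that (3) implies (4).

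Here is an outline. Fix $\kappa \in C$. The satisfaction relation of $L_\kappa$ extends to a $\kappa$-class $X_0$, which is a satisfaction relation for $L$. The class $X_{k+1}$ is obtained from $X_k$ by substituting $\kappa$ for the last argument and extending the result to a $\kappa$-class. By Lemma \ref{properties of classes} (III), substituting any larger element of $C$ has the same effect. The arguments of a formula can then be eliminated one at a time, which gives indiscernibility. Since $C$ might have ordertype only $\omega$, the indiscernibles are taken from a $\Delta_1$ class which includes $C \setminus \kappa$.

\medskip
Let $\Phi$ be a Borel presentation of $L$ with code $\bar\varepsilon$. Let $z$ be a real coding the membership relation on the transitive closure of $\{\bar\varepsilon\}$. Then $\bar\varepsilon \in H(z)$. Well-foundedness, ranks, collapsing functions, and the levels of $L$ are absolute for $H(z)$. So $\Phi$ is a Borel presentation of $L$ in $H(z)$. By the remark after Definition \ref{zero sharp}, it suffices to show that $0^\sharp$ exists there. Hence one may assume the setting of Definition \ref{setting}. Fix $\kappa \in C$.

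Identify first order formulas with natural numbers. Let $X_0$ be the $\kappa$-class whose intersection with $L_\kappa$ is the set of sequences $\langle \varphi, a_1, \dots, a_m\rangle \in L_\kappa$ so that the free variables of $\varphi$ are among $v_1, \dots, v_m$ and $L_\kappa \models \varphi(a_1, \dots, a_m)$. Consider the statement that $X_0$ obeys Tarski's recursive clauses for satisfaction in $(L,\in)$. Since $L$, $X_0$, and $L \setminus X_0$ are $\Sigma_1$, this statement is $\Pi_2$ with parameters in $\CA_\kappa$. It holds in $\CA_\kappa$, and therefore in $\CA_\sigma$ for each $\sigma \in C \setminus \kappa$. So for every such $\sigma$,
\begin{equation}\label{satisfaction}
\langle \varphi, a_1, \dots, a_m\rangle \in X_0 \iff L_\sigma \models \varphi(a_1, \dots, a_m) \qquad (a_1, \dots, a_m \in L_\sigma).
\end{equation}
In particular, the structures $L_\sigma$ for $\sigma \in C \setminus \kappa$ form an elementary chain.

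For the rest of the proof, $s$ ranges over finite sequences of constructible sets. Given the $\kappa$-class $X_k$, the set $\{s \in L_\kappa : s \cat \langle\kappa\rangle \in X_k\}$ is constructible, because $X_k \cap L_{\kappa + \omega} \in L$ by Lemma \ref{properties of classes} (II). Let $X_{k+1}$ be the $\kappa$-class with
\begin{equation}\label{derivative}
X_{k+1} \cap L_\kappa = \{s \in L_\kappa : s \cat \langle\kappa\rangle \in X_k\}.
\end{equation}
(Formally, this is a recursion within a countable set. By separation, the names $\nu \in \CA_\kappa$ with $X_\nu \cap L_\kappa \in L$ form a set $N$, and (\ref{derivative}) defines a binary relation on $N$. By Lemma \ref{properties of classes}, each element of $N$ has a successor under this relation. Choosing least successors in an enumeration of $N$ gives a sequence $\bar\nu = \langle \nu_k : k \in \omega\rangle$ with $X_k = X_{\nu_k}$.)

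For each $k \in \omega$, let $Y_k$ be the class of limit ordinals $\alpha$ so that
$$(\forall s \in L_\alpha)(s \cat \langle\alpha\rangle \in X_k \Leftrightarrow s \in X_{k+1}).$$
$Y_k$ is $\Delta_1$ in $\nu_k$, $\nu_{k+1}$, and $\bar\varepsilon$. The set $Y_k \cap L_\kappa$ is definable over $L_\kappa$ from the constructible predicates $X_k \cap L_\kappa$ and $X_{k+1} \cap L_\kappa$, so it is constructible. Thus $Y_k$ is a $\kappa$-class. By (\ref{derivative}), $\kappa \in Y_k$. By Lemma \ref{properties of classes} (III), $C \setminus \kappa \subseteq Y_k$.

Let $D = \bigcap_{k \in \omega} Y_k$. It is unbounded since it includes $C \setminus \kappa$. It is $\Delta_1$ in the parameters $\bar\nu$ and $\bar\varepsilon$. By $\Sigma_1$-recursion, its increasing enumeration $\langle i_\xi : \xi \in \ON\rangle$ is defined on all ordinals, and each proper initial segment of this enumeration is a set.

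Suppose $\alpha_1 < \dots < \alpha_k$ belong to $D$ and $s \in L_{\alpha_1}$. For $1 \leq j \leq k$, the sequence $s \cat \langle \alpha_1, \dots, \alpha_{j-1}\rangle$ belongs to $L_{\alpha_j}$, and $\alpha_j \in Y_{k-j}$. So
$$s \cat \langle \alpha_1, \dots, \alpha_j\rangle \in X_{k-j} \iff s \cat \langle \alpha_1, \dots, \alpha_{j-1}\rangle \in X_{k-j+1}.$$
Combining these $k$ equivalences gives
\begin{equation}\label{indiscernibility}
s \cat \langle \alpha_1, \dots, \alpha_k\rangle \in X_0 \iff s \in X_k.
\end{equation}
The right side does not mention $\alpha_1, \dots, \alpha_k$. By (\ref{satisfaction}), $D \cap \sigma$ is a set of indiscernibles for $L_\sigma$ whenever $\sigma \in C \setminus \kappa$.

Choose $\sigma \in C \setminus \kappa$ above $i_\omega$, and let $T$ be the theory of $(L_\sigma, \in, i_k)_{k \in \omega}$. $T$ is a blueprint. By (\ref{satisfaction}), neither $T$ nor the values of Skolem terms depend on the choice of $\sigma$. The three conditions of Definition \ref{zero sharp} are verified as follows.

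(a) Given an infinite $\alpha$, take $\sigma$ above $i_\alpha$. Then $\mathcal{M}(T,\alpha)$ is isomorphic to the Skolem hull of $\{i_\xi : \xi < \alpha\}$ in $L_\sigma$, which is well-founded.

(b) Suppose $t(i_0, \dots, i_{n-1})$ is an ordinal. It is less than $i_\xi$ for some $\xi \geq n$, since $D$ is unbounded. Take $\sigma$ above $i_\xi$. By indiscernibility in $L_\sigma$, it is less than $i_n$.

(c) Suppose $\gamma = t(i_0, \dots, i_{m+n}) < i_m$. Let $\varphi$ be the formula $v_1 = t(v_2, \dots, v_{m+n+2})$, and let $s = \langle \varphi, \gamma, i_0, \dots, i_{m-1}\rangle$. Then $s \in L_{i_m}$. Applying (\ref{indiscernibility}) to $i_m, \dots, i_{m+n}$ shows that $s \in X_{n+1}$. Applying it to $i_{m+n+1}, \dots, i_{m+2n+1}$ then shows that $\gamma = t(i_0, \dots, i_{m-1}, i_{m+n+1}, \dots, i_{m+2n+1})$.

Hence $0^\sharp$ exists.
\end{proof}

The proof relativizes to any real $a$ on replacing $L$ by $L[a]$ and choosing $z \geq_T a$. So $\PCA{3}$ proves, for each real $a$ separately, that $\Sigma_1^1(a)$ determinacy is equivalent to the existence of $a^\sharp$.

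Harrington \cite{Harrington} also obtained sharps from the completeness of all non-Borel analytic sets. Clause (3) brings this result into second order arithmetic as well. Say that a set $B$ is \emph{Borel $\Pi^1_1$-hard} if there is a Borel function $f$ so that a tree $y$ is well-founded if and only if $f(y) \in B$.

\begin{corollary}\label{completeness}
$\PCA{3}$ proves that if every lightface $\Pi^1_1$ set is either Borel or Borel $\Pi^1_1$-hard, then $0^\sharp$ exists.
\end{corollary}

\begin{proof}
Let $B$ be the $\Pi^1_1$ set of those $E$ so that $(\omega,E)$ is a well-founded model of $\KP$. The heights of these models are unbounded, so $B$ is not Borel by $\Sigma_1^1$-boundedness. Let $f$ witness that $B$ is Borel $\Pi^1_1$-hard, and let the real $w$ code $f$. Given $y$, let $\langle U_e : e \in \omega\rangle$ be the standard enumeration of the trees primitive recursive in $y \oplus w$. Let $\Phi(y)$ be the disjoint union of the relations $f(U_e)$. Then $\Phi$ is Borel.

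Let $y$ be a well-founded tree. Suppose each $f(U_e)$ which belongs to $B$ has height at most $|y|$. Then $U_e$ is well-founded if and only if $f(U_e)$ is a model of $\KP$ whose ordinals embed into the Kleene--Brouwer ordering of $y$. This is a $\Sigma_1^1(y \oplus w)$ definition of a complete $\Pi^1_1(y \oplus w)$ set, which is impossible. So some $f(U_e)$ is isomorphic to an admissible set containing $|y|$, and hence including $L_{|y|}$. Thus $\Phi$ is a Borel presentation of $L$, and Theorem \ref{main theorem} applies.
\end{proof}

It is not shown here that the base theory is optimal.

\begin{question}\label{weaker base theory}
Does $\PCA{2}$ prove that $\Det$ implies the existence of $0^\sharp$? Does $\PCA{1}$?
\end{question}

In $\PCA{2}$, the analogue of Fact \ref{inner model} supplies only $\Sigma_1$-elementary levels of $L[z]$. Lemmas \ref{names exist} and \ref{local definability} hold for such levels with the same proofs. However, the proof of Lemma \ref{properties of classes} transfers a $\Pi_2$ statement and the $\Sigma_3$ formula $\theta$ upward, and $\Sigma_1$-elementarity does not justify either step.

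\end{document}
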